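\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\Hi}{\mathcal H^\infty}
\newcommand{\db}{\bar\partial}

\title[Scattering for KP-II and the inviscid limit of KPB-II]
{Large data scattering for the KP-II equation in the critical space, and the inviscid limit of the KP-Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every real initial value in the scale-invariant space
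$\dot H^{-1/2,0}(\R^2)$, whatever its size, gives a solution of the KP-II
equation which scatters. More precisely, an analytic diffeomorphism of this
space conjugates the KP-II flow to the linear flow. We deduce that the
KP-Burgers equation is well-posed in the same space, uniformly in time and in
the viscosity, and we describe its inviscid limit uniformly on $[0,\infty)$.
Finally, the critical norm can grow from $R$ to $\exp(cR^2)$, and this rate is
sharp.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns real solutions on $\R^2$ of the Cauchy problem for the
Kadomtsev--Petviashvili--Burgers equation (KPB-II) with viscosity $\nu>0$,
\begin{equation}\label{KPB}
\left\{\begin{array}{l}
(u_t+u_{xxx}-\nu u_{xx}+6uu_x)_x+3u_{yy}=0,\\
u(0,x,y)=\varphi(x,y),
\end{array}\right.
\end{equation}
and for its inviscid form, the KP-II equation,
\begin{equation}\label{KP}
\left\{\begin{array}{l}
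(u_t+u_{xxx}+6uu_x)_x+3u_{yy}=0,\\
u(0,x,y)=\varphi(x,y).
\end{array}\right.
\end{equation}
Both describe long waves which travel mainly in the $x$ direction. They extend
the KdV--Burgers and KdV equations to two dimensions. The coefficients $6$ and
$3$ disappear if $u$ is replaced by $6u(t,x,\sqrt3y)$.

The scaling $u\mapsto\ell^2u(\ell^3t,\ell x,\ell^2y)$ preserves \eqref{KP} and
multiplies the viscosity in \eqref{KPB} by $\ell$. It leaves the norm of the
anisotropic Sobolev space $\dot H^{-1/2,0}(\R^2)$ unchanged. This is therefore
the natural space for questions which involve all times or all viscosities.

For \eqref{KPB} with fixed $\nu$, Molinet and Ribaud \cite{MR} obtained global
solutions in $L^2$. Kojok \cite{Ko} reached $H^{s_1,s_2}$ with $s_1>-\frac12$,
$s_2\geq0$, and showed that the flow map is not $C^2$ on $H^{s,0}$ for
$s<-\frac12$. His estimates use the dissipation and are not uniform as
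$\nu\to0$. For the KdV--Burgers equation, uniform estimates and the inviscid
limit on bounded time intervals are due to Guo and Wang \cite{GW}.

For \eqref{KP}, Bourgain \cite{Bo} proved global well-posedness in $L^2$, and
Isaza and Mej\'ia \cite{IM} extended it to $H^{s,0}$, $s>-\frac1{14}$. The local
theory was lowered to $s>-\frac13$ in \cite{TT} and to $s>-\frac12$ in
\cite{Ha}. Hadac, Herr and Koch \cite{HHK} then treated $\dot H^{-1/2,0}$, where
they proved local well-posedness for all data and scattering for small data.
The small data scattering operator is the identity \cite{Sc}. Recently Chen
\cite{Ch} proved scattering in $L^2$ for large $L^2$ data which satisfy a
localization condition, and showed that it can fail without one. To our
knowledge, scattering for large data in the critical space has remained open.

We solve this problem here. We show that the wave operator of \cite{HHK}
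extends to an analytic diffeomorphism of the whole real space
$\dot H^{-1/2,0}$. Every solution scatters, and its global Strichartz norm is
bounded in terms of the critical norm of the data. The same change of variables
turns \eqref{KPB} into its linear part, up to a term which is integrable in
time. This gives a theory for \eqref{KPB} at the critical regularity with
constants independent of $\nu$ and of time, and an inviscid limit which is
uniform in time. We also show by an example that our bound on the critical norm
is optimal. Our class of data and that of \cite{Ch} do not contain each other:
we need no localization and no $L^2$ regularity, but the homogeneous norm
restricts the low $x$-frequencies.

We use the $\db$ formulation of the inverse scattering transform
\cite{ABF,ZM,Wi}. Our model is the nonlinear Plancherel theorem of Nachman,
Regev and Tataru \cite{NRT} for the defocusing Davey--Stewartson II equation.
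For KP-II the phase is not linear in the spectral variable, it degenerates on
the real axis, and half a derivative of the reconstructed function has to be
estimated. The main new estimate, Proposition \ref{main}, handles this by
combining a formula for differences with weights which degenerate on that axis.
We never solve the direct scattering problem at complex spectral values.
Instead, the conjugation and the scattering are continued analytically from
small data, a device used in \cite{Ch} for an $L^2$ Plancherel identity.
Surjectivity comes from the symplectic structure and a trace formula, as for
the Birkhoff coordinates of KdV \cite{KaP}. The functional in our trace formula
is convex, and this is why the viscosity makes it decrease.

Section \ref{Not} contains the notation and the statements. Section \ref{Lin}
gives weighted linear estimates, and Section \ref{Mul} uses them to construct
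the wave operator. The convex functional is studied in Section \ref{Fun}.
Sections \ref{P1} and \ref{P2} contain the proofs of the results on \eqref{KP}
and \eqref{KPB}. The example is in Section \ref{Ex}.

\section{Notations and main results}\label{Not}

The letters $c,C$ denote positive constants which depend at most on fixed
exponents, and $A\lesssim B$ means $A\leq CB$. The letter $K$ denotes constants
which may also depend on a bound $R$ for the data. The Fourier transform in
$(x,y)$ is unitary, with dual variables $(\xi,\eta)$. We write $H_\C$ for the
complex space $\dot H^{-1/2,0}(\R^2)$, with norm
\[
\|f\|^2=\int_{\R^2}|\xi|^{-1}|\hat f(\xi,\eta)|^2\,d\xi d\eta,
\]
and $H$ for the subspace of its real elements. Two dense subspaces are
\[
\cD=\{f:\hat f\in C_c^\infty(\{\xi\neq0\})\},\qquad
\Hi=\{f:\partial^\alpha f\in H_\C\text{ for all }\alpha\}.
\]
We have $\Hi\subset H^\infty(\R^2)$, and $\partial_x(fg)\in\Hi$ for
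$f,g\in H^\infty(\R^2)$. Let
\[
S=-\partial_x^3-3\partial_x^{-1}\partial_y^2,\qquad U(t)=e^{tS},\qquad
P(\xi,\eta)=\xi^3-3\eta^2/\xi,
\]
so that $U(t)$ has symbol $e^{itP}$. It satisfies the Strichartz estimate
\cite{Sa}
\begin{equation}\label{Str}
\|U(t)f\|_{L^4(\R^3)}\lesssim\|f\|_{L^2}.
\end{equation}
We measure solutions of \eqref{KP} by
\[
\|u\|_\cX=\sup_{t\in\R}\|u(t)\|+\big\||D_x|^{-1/2}u\big\|_{L^4(\R^3)}.
\]
For \eqref{KPB} we use the space $E_\nu$ of all $u\in C([0,\infty);H)$ with
\[
\|u\|_{E_\nu}=\sup_{t\geq0}\|u(t)\|+\Big(\nu\int_0^\infty\|u_x(t)\|^2dt\Big)^{1/2}<\infty .
\]

Let $Z(I)\subset C(I;H_\C)$ be the space $\dot Z^{-1/2}(I)$ of \cite{HHK}. A
solution of \eqref{KP} in $Z(I)$ is a solution of Duhamel's equation, which has
its usual meaning when $u\in C(I;\Hi)$. We only need the following facts from
\cite{HHK} (Theorems 1.1 and 1.2, Corollary 1.3 and Section 2 there).
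\begin{enumerate}
\item[(Z1)] If $u\in Z(\R)$, then $\|u\|_\cX\lesssim\|u\|_{Z(\R)}$, and
$U(-t)u(t)$ has limits in $H_\C$ as $t\to\pm\infty$.
\item[(Z2)] For every compact subset of $H$ there are a neighbourhood and a
time $T>0$ such that data in this neighbourhood have a unique solution in
$Z([-T,T])$. It depends analytically on the data.
\item[(Z3)] There is a bounded holomorphic map $f\mapsto u^f$ from a ball
$\{\|f\|<\delta\}$ of $H_\C$ to $Z(\R)$, commuting with translations in $(x,y)$,
such that $u^f$ solves KP-II and $U(-t)u^f(t)\to f$ as $t\to-\infty$.
\end{enumerate}

\begin{rem}\label{soft}
Two elementary facts will be used repeatedly.

(a) The space $\Hi$ consists of those $f$ whose translates depend smoothly, in
$H_\C$, on the translation parameter. Hence a smooth map which commutes with
translations preserves $\Hi$ and is smooth there.

(b) Suppose that a map with values in a Hilbert space is defined on the
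intersection of an open set $\Omega\subset H_\C$ with a dense subspace, is
bounded there, and is holomorphic on the complex lines of that subspace. By
Cauchy's estimates it extends to a holomorphic map on $\Omega$ with the same
bound.
\end{rem}

Our results are the following.

\begin{theorem}\label{Th1}
There is a real analytic diffeomorphism $\cW:H\to H$ with the following
properties. The maps $\cW$ and $\cW^{-1}$, and each of their derivatives, are
bounded on bounded sets. If $\varphi\in H$ and $f=\cW^{-1}(\varphi)$, then
\begin{equation}\label{conj}
u(t)=\cW(U(t)f),\qquad t\in\R,
\end{equation}
is the unique solution of \eqref{KP} which belongs to $Z(I)$ for every compact
interval $I$. It satisfies
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|u(t)-U(t)f\|=0
\end{equation}
and
\begin{equation}\label{bounds}
\|f\|\leq\sup_{t\in\R}\|u(t)\|\leq C\|\varphi\|e^{C\|\varphi\|^2},\qquad
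\|u\|_\cX\leq C\|f\|e^{C\|f\|^2}.
\end{equation}
\end{theorem}

In particular the KP-II flow is Lipschitz on bounded subsets of $H$, uniformly
in $t\in\R$.

For real $\varphi\in\Hi$ and $\nu>0$, equation \eqref{KPB} has a global solution
$u_\nu\in C([0,\infty);H^\infty)$, by \cite[Theorem 2.1]{Ko} and scaling.
Duhamel's formula shows that $u_\nu\in C([0,\infty);\Hi)$.

\begin{theorem}\label{Th2}
For every $\nu>0$ the map $\varphi\mapsto u_\nu$ has a unique continuous
extension from $H$ to $E_\nu$, whose values solve \eqref{KPB} in the sense of
distributions. For every $R$ there is $K$, independent of $\nu$, such that
\begin{equation}\label{unif}
\sup_{t\geq0}\|u_\nu(t)\|\leq C\|\varphi\|e^{C\|\varphi\|^2},\qquad
\|u_\nu-\tilde u_\nu\|_{E_\nu}\leq K\|\varphi-\tilde\varphi\|
\end{equation}
whenever $\|\varphi\|,\|\tilde\varphi\|\leq R$. Moreover, if $u$ is the solution
of \eqref{KP} with the same initial value $\varphi\in H$, then
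\begin{equation}\label{limit}
\lim_{\nu\to0}\ \sup_{t\geq0}\big\|u_\nu(t)-e^{\nu t\partial_x^2}u(t)\big\|=0 .
\end{equation}
In particular $u_\nu\to u$ in $C([0,T];H)$ for every $T>0$.
\end{theorem}

\begin{theorem}\label{Th3}
There are $c>0$ and initial values $\varphi\in H\cap C_c^\infty(\R^2)$ of
arbitrarily large norm for which the solution of \eqref{KP} satisfies
\[
\lim_{t\to\pm\infty}\|u(t)\|\geq e^{c\|\varphi\|^2}.
\]
\end{theorem}

\section{Linear estimates in weighted spaces}\label{Lin}

The spectral variable is $k=\lambda+i\kappa\in\C$, and $dk$ is Lebesgue measure.
We set
\[
\check g(k)=g(\bar k),\qquad
\cC g(k)=\frac1\pi\int\frac{g(k')}{k-k'}\,dk',\qquad
\|g\|_{L^p_a}=\big\||\kappa|^ag\big\|_{L^p(\C)} .
\]
Thus $\db\,\cC g=g$. We call $g$ \emph{symmetric} if $\check g=\bar g$.

We identify $k\in\C\setminus\R$ with the frequency
\[
(\xi,\eta)=(-2\kappa,-4\lambda\kappa),\qquad d\xi d\eta=8|\kappa|\,dk .
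\]
With $\theta(k)=kx+k^2y-4k^3t$ we then have
\[
\theta(\bar k)-\theta(k)=i\Phi,\qquad\Phi=x\xi+y\eta+tP(\xi,\eta).
\]
To $f\in\cD$ we associate the functions
\begin{equation}\label{Fq}
F(k)=i\,\mathrm{sgn}(\xi)\hat f(\xi,\eta),\qquad q(k)=F(k)e^{i\Phi},
\end{equation}
which belong to $C_c^\infty(\C\setminus\R)$. They are symmetric when $f$ is
real, and
\begin{equation}\label{linpart}
\|f\|=2\|F\|_{L^2}=2\|q\|_{L^2},\qquad
-\frac2\pi\,\partial_x\int q\,dk=U(t)f .
\end{equation}

We recall two weighted inequalities. Let $1<p<r<\infty$ and
$\frac1p-\frac1r=\frac\alpha2$, and let $I_\alpha$ be convolution with
$|k|^{\alpha-2}$. For a weight $\omega$ put
\[
[\omega]=\sup_Q\Big(\frac1{|Q|}\int_Q\omega^r\Big)^{1/r}
\Big(\frac1{|Q|}\int_Q\omega^{-p'}\Big)^{1/p'},
\]
where $Q$ runs over all squares. By \cite{MW}, and \cite{LMPT} for the
dependence on $[\omega]$,
\begin{equation}\label{MW}
\|\omega I_\alpha g\|_{L^r}\leq C[\omega]^C\|\omega g\|_{L^p}.
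\end{equation}
For $\omega=|\kappa|^a$ we have $[\omega]<\infty$ when
$-\frac1r<a<\frac1{p'}$. Secondly, the weighted Calder\'on--Zygmund theorem
\cite{CF} gives
\begin{equation}\label{CZ}
\|\nabla\cC g\|_{L^p_a}\lesssim\|g\|_{L^p_a},\qquad
1<p<\infty,\quad-\tfrac1p<a<\tfrac1{p'} .
\end{equation}

We call a pair $(r,a)$ \emph{admissible} if
\[
2<r<\infty,\qquad-\tfrac1r<a<\tfrac12-\tfrac1r .
\]
In this case \eqref{MW} shows that $\cC:L^p_a\to L^r_a$, where
$\frac1p=\frac12+\frac1r$. So the complex linear operator
\[
T_qw=\cC(q\check w)
\]
has norm at most $C\|q\|_{L^2}$ on $L^r_a$.

The next lemma is a weighted counterpart of the resolvent bound of \cite{NRT}.
Its proof uses the similarity principle of Bers and Vekua; see \cite{BBC} for
that principle with $L^2$ coefficients.

\begin{lemma}\label{res}
Let $(r,a)$ be admissible and $R>0$. Let $q=q_1+iq_2$, where
$q_1,q_2\in C_c^\infty(\C\setminus\R)$ are symmetric, $\|q_1\|_{L^2}\leq R$ and
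$\|q_2\|_{L^2}\leq ce^{-CR^2}$. Then $1-T_q$ is invertible on $L^r_a$, and its
inverse has norm at most $Ce^{CR^2}$.
\end{lemma}

\begin{proof}
By a Neumann series we may assume $q_2=0$. By the method of continuity, applied
to $sq$ with $0\leq s\leq1$, it suffices to prove
\begin{equation}\label{apriori}
\|w\|_{L^r_a}\leq Ce^{CR^2}\|g\|_{L^r_a},\qquad g=w-T_qw .
\end{equation}
The operator $T_q$ commutes with the antilinear involution
$w\mapsto\overline{\check w}$. We may therefore assume that $w$ and $g$ are
symmetric.

The function $v=T_qw=w-g$ belongs to $W^{1,p}_{loc}$ and tends to $0$ at
infinity. It satisfies
\[
\db v=q\bar v+q\bar g=bv+q\bar g,
\]
where $b=q\bar v/v$ on $\{v\neq0\}$ and $b=0$ elsewhere. Since $|b|\leq|q|$, the
function $\sigma=\cC b$ is bounded, and $\|\nabla\sigma\|_{L^2}\lesssim R$. We
have $\db(e^{-\sigma}v)=e^{-\sigma}q\bar g$, so Liouville's theorem gives
\begin{equation}\label{simil}
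v=e^\sigma\cC(e^{-\sigma}q\bar g).
\end{equation}

Let $\sigma_Q$ be the mean of $\sigma$ on a square $Q$. Trudinger's inequality
\cite{Tr} says that the mean of $\exp(c|\sigma-\sigma_Q|^2/R^2)$ on $Q$ is
bounded. Hence
\[
\frac1{|Q|}\int_Qe^{\beta|\sigma-\sigma_Q|}\leq Ce^{C\beta^2R^2},\qquad\beta>0 .
\]
Put $\omega=|\kappa|^ae^{\mathrm{Re}\,\sigma}$. The inequalities on $a$ are
strict, so we can apply H\"older's inequality in the two means which define
$[\omega]$, with an exponent close to $1$ on the power of $|\kappa|$. This gives
$[\omega]\leq Ce^{CR^2}$. By \eqref{simil} and \eqref{MW},
\[
\|v\|_{L^r_a}\leq Ce^{CR^2}\|q\bar g\|_{L^p_a}\leq Ce^{CR^2}R\,\|g\|_{L^r_a},
\]
and \eqref{apriori} follows.
\end{proof}

We now bring in the variables $(t,x,y)$. For $2\leq r\leq\infty$, let $X_r$
denote either of the two scales
\[
X_r=L^\infty_tL^r_{x,y}\qquad\text{or}\qquad X_r=L^{2r}_{t,x,y}.
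\]
The following proof combines the Hausdorff--Young inequality with fractional
integration, as is customary for the Davey--Stewartson scattering transform;
compare \cite{BU,NRT}.

\begin{lemma}\label{HY}
If $(r,a)$ is admissible and $F\in C_c^\infty(\C\setminus\R)$, then
\[
\Big\|\,\|\cC(Fe^{\pm i\Phi})\|_{L^r_a}\Big\|_{X_r}\lesssim\|F\|_{L^2_{a-1/r}} .
\]
\end{lemma}

\begin{proof}
Let $s=r'\in(1,2)$. We interpolate Plancherel's theorem, or \eqref{Str}, with
the trivial estimate from $L^1$ to $L^\infty$. This gives
\[
\Big\|\int g(\xi,\eta)e^{\pm i\Phi}\,d\xi d\eta\Big\|_{X_r}\lesssim\|g\|_{L^s(d\xi d\eta)} .
\]
Fix $k$. Taking the Jacobian $8|\kappa'|$ into account, and using $1-s=-s/r$, we
obtain
\[
\|\cC(Fe^{\pm i\Phi})(k)\|_{X_r}^s\lesssim
\int\frac{|F(k')|^s|\kappa'|^{1-s}}{|k-k'|^s}\,dk'
=I_{2-s}\big(|\kappa|^{-s/r}|F|^s\big)(k).
\]
Now apply \eqref{MW} with the exponents $2/s$ and $r/s$ and the weight
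$|\kappa|^{as}$. The relation $\frac s2-\frac sr=\frac{2-s}2$ holds, and the
condition $-\frac sr<as<1-\frac s2$ is exactly admissibility. We get
\[
\Big\|\,\|\cC(Fe^{\pm i\Phi})\|_{X_r}\Big\|_{L^r_a}\lesssim\|F\|_{L^2_{a-1/r}} .
\]
All the exponents of $X_r$ are at least $r$, so Minkowski's inequality finishes
the proof.
\end{proof}

\section{Multilinear estimates and the wave operator}\label{Mul}

We fix $c$ and $C$ so that Lemma \ref{res} applies to the pairs $(6,\frac16)$ and
$(12,\frac1{12})$, and we define
\[
\Omega_R=\{f_1+if_2:\ f_1,f_2\in H,\ \|f_1\|<R,\ \|f_2\|<ce^{-CR^2}\}.
\]
This set is open, convex, and invariant under translations and under $U(t)$. We
decrease $\delta$ in (Z3) so that the ball of radius $\delta$ lies in
$\Omega_1$.

For $q$ as in Lemma \ref{res}, put $m=m[q]=1+(1-T_q)^{-1}\cC q$. By elliptic
regularity $m$ is smooth, and it is the only smooth solution of
\begin{equation}\label{dbar}
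\db m=q\check m,\qquad m(k)\to1\quad(k\to\infty).
\end{equation}
Indeed, for any solution $m-1$ is $O(1/|k|)$, and so belongs to every admissible
$L^r_a$. For large $|k|$ we have
\[
m=1+\frac{\mu[q]}k+\frac{m_2}{k^2}+\cdots,\qquad
\mu[q]=\frac1\pi\int q\check m\,dk .
\]
For $f\in\cD\cap\Omega_R$ and $q$ as in \eqref{Fq}, we define
\begin{equation}\label{recon}
u[f](t,x,y)=-2\,\partial_x\mu[q].
\end{equation}
The function $\mu[q]$ is smooth in $(t,x,y)$, and bounded by Lemma \ref{res}. It
is holomorphic along the complex lines of $\cD$, together with all its
derivatives in $(t,x,y)$. If $f$ is real, then $m$ is symmetric by uniqueness,
and $u[f]$ is real.

\subsection{Comparison with the small data theory}
Given smooth functions $u$ and $v$ with $v_x=u_y$, let
\[
L=\partial_y-\partial_x^2-u,\qquad B=4\partial_x^3+6u\partial_x+3u_x+3v .
\]
A direct computation gives the Lax identity
\begin{equation}\label{Lax}
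[L,B]=u_{xxx}+6uu_x+3v_y .
\end{equation}
The first assertion below is the classical dressing argument \cite{ZM}. For the
others, compare \cite{Ch,Sc}.

\begin{lemma}\label{small}
If $f\in\cD\cap\Omega_R$, then $u[f]$ is a smooth solution of KP-II. If $f\in\cD$
and $\|f\|<\delta$, then $u[f]=u^f$. Finally, $U(-t)u^f(t)\to f$ as
$t\to+\infty$ for every $f\in H_\C$ with $\|f\|<\delta$.
\end{lemma}

\begin{proof}
Write $\mu=\mu[q]$, $u=-2\mu_x$, $v=-2\mu_y$ and $\psi=e^\theta m$. Then
\eqref{dbar} reads $\db\psi=F\check\psi$. Since $F$ does not depend on
$(t,x,y)$, the functions $L\psi$ and $(\partial_t+B)\psi$ satisfy the same
equation. The function
\[
e^{-\theta}L\psi=m_y-m_{xx}-2km_x-um
\]
tends to $0$ as $k\to\infty$, so it vanishes by uniqueness. Its coefficient of
$1/k$ gives $2\partial_xm_2=\mu_y-\mu_{xx}-u\mu$. Next,
\[
e^{-\theta}(\partial_t+B)\psi=(12\mu_x+6u)k
+(12\mu_{xx}+12\partial_xm_2+6u\mu+3u_x+3v)+O(1/|k|),
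\]
and both brackets are zero. So $(\partial_t+B)\psi=0$ as well. By \eqref{Lax},
$u_t+u_{xxx}+6uu_x+3v_y=0$, which proves the first assertion.

Let $f\in\cD$ with $\|f\|<\delta$, and expand
\[
u[sf]=\sum_{n\geq1}s^nu_n,\qquad u^{sf}=\sum_{n\geq1}s^n\tilde u_n,\qquad|s|\leq1 .
\]
By Remark \ref{soft}(a), $\tilde u_n\in C(\R;\Hi)$. By \eqref{linpart},
$u_1=U(t)f=\tilde u_1$. The Neumann series gives
\[
u_n=-\frac2{\pi^n}\,\partial_x\int
\frac{q(k_1)\cdots q(k_n)}{(\bar k_1-k_2)\cdots(\bar k_{n-1}-k_n)}\,dk_1\cdots dk_n ,
\]
and this integral converges absolutely. In particular $\hat u_n(t)\in L^1(\R^2)$.
Let $\zeta_j$ be the frequency of $k_j$. For $\chi\in C_c^\infty(\{\xi\neq0\})$
we have
\[
\int\chi e^{-itP}\hat u_n(t)\,d\xi d\eta
=\int A(k_1,\dots,k_n)\,e^{it(\sum P(\zeta_j)-P(\sum\zeta_j))}\,dk_1\cdots dk_n,
\]
with $A\in L^1$ independent of $t$. For $n\geq2$ the phase is a nonconstant
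rational function. Its gradient is nonzero almost everywhere, so the image of
the measure $A\,dk_1\cdots dk_n$ under the phase is absolutely continuous. By the
Riemann--Lebesgue lemma,
\begin{equation}\label{RL}
\int\chi e^{-itP}\hat u_n(t)\,d\xi d\eta\longrightarrow0\qquad
(t\to\pm\infty,\ n\geq2).
\end{equation}

Suppose that $n\geq2$ and $u_j=\tilde u_j$ for $j<n$. Then $d=u_n-\tilde u_n$
solves the linear KP-II equation, so $e^{-itP}\hat d(t)$ does not depend on $t$
in $\{\xi\neq0\}$. Letting $t\to-\infty$ and using \eqref{RL} and (Z3), we find
that it vanishes there. As $\hat d(t)$ is locally integrable, $d=0$. By
induction $u[f]=u^f$.

By (Z1), $U(-t)\tilde u_n(t)$ has a limit as $t\to+\infty$. For $n\geq2$ this
limit is $0$ by \eqref{RL}. This proves the last assertion for $f\in\cD$, and the
general case follows by density.
\end{proof}

\subsection{The main estimate}
The linear and quadratic parts of $u[f]$ are controlled by Lemma \ref{small}. It
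remains to estimate
\[
\cR[q]=\mu[q]-\frac1\pi\int q\,dk-\frac1\pi\int\check q\,\cC q\,dk .
\]

\begin{lemma}\label{diff}
Let $q$ and $q'$ satisfy the hypotheses of Lemma \ref{res}, and put
$N_r=\|\cC q'\|_{L^r_{1/r}}+\|\cC\check q\|_{L^r_{1/r}}$. Then
\[
|\cR[q']-\cR[q]|\leq Ce^{CR^2}\,\|\cC(q'-q)\|_{L^3_{-1/6}}\,\big(N_6+N_{12}^2\big).
\]
\end{lemma}

\begin{proof}
Let $p=q'-q$ and $q''=-\check q$. The function $q''$ also satisfies the
hypotheses of Lemma \ref{res}. Write
\[
m'=m[q']=1+w',\qquad w'=\cC q'+v',\qquad v'=\cC(q'\check w'),
\]
and define $m'',w'',v''$ from $q''$ in the same way. We integrate
\[
\db(m'm'')=q'\check m'm''-\check q\,m'\check m''
\]
over $\C$, and change $k$ to $\bar k$ in the last term. This gives
\[
\mu[q']+\mu[q'']=\frac1\pi\int p\,\check m'm''\,dk .
\]
The case $q'=q$ shows that $\mu[q'']=-\mu[q]$. Since $\cC$ is antisymmetric,
\[
\int\check q'\,\cC q'-\int\check q\,\cC q=\int\check p\,\cC q'+\int p\,\cC q'' .
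\]
Subtracting the linear and quadratic terms and integrating by parts, we find
\begin{equation}\label{ibp}
\cR[q']-\cR[q]=\frac1\pi\int pG\,dk=-\frac1\pi\int\cC p\;\db G\,dk,\qquad
G=\check v'+v''+\check w'w'' .
\end{equation}
There is no boundary term, because $\cC p$ and $G$ are $O(1/|k|)$.

It suffices to bound $\nabla G$ in $L^{3/2}_{1/6}$. Let $K=Ce^{CR^2}$. Lemma
\ref{res} gives
\[
\|w'\|_{L^6_{1/6}}\leq KN_6,\qquad\|w'\|_{L^{12}_{1/12}}\leq KN_{12}.
\]
By \eqref{CZ} and H\"older's inequality it follows that
\[
\|\nabla\cC q'\|_{L^2}\leq K,\qquad
\|\nabla v'\|_{L^{3/2}_{1/6}}\leq KN_6,\qquad
\|\nabla v'\|_{L^{12/7}_{1/12}}\leq KN_{12}.
\]
The same bounds hold for $q'',w'',v''$, and all these norms are invariant under
$k\mapsto\bar k$. This controls the gradients of the first two terms of $G$. For
the third, we use $\frac23=\frac16+\frac12=\frac1{12}+\frac7{12}$ to get
\begin{align*}
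\|w''\nabla\check w'\|_{L^{3/2}_{1/6}}
&\leq\|w''\|_{L^6_{1/6}}\|\nabla\cC q'\|_{L^2}
+\|w''\|_{L^{12}_{1/12}}\|\nabla v'\|_{L^{12/7}_{1/12}}\\
&\leq K(N_6+N_{12}^2).
\end{align*}
The term $\check w'\nabla w''$ is estimated in the same way.
\end{proof}

The integration by parts in \eqref{ibp} is what allows us to use Lemma
\ref{res}. A direct estimate of $\int p\check w'w''$ leads to the pair
$(4,\frac14)$, which is not admissible.

\begin{proposition}\label{main}
For $f\in\cD\cap\Omega_R$ we have $\|u[f]\|_\cX\leq Ce^{CR^2}\|f\|$.
\end{proposition}

\begin{proof}
We have $u[f]=u_1+u_2-2\partial_x\cR$, where $\cR=\cR[q]$ is regarded as a
function of $(t,x,y)$ and $u_n$ is homogeneous of degree $n$ in $f$. Lemma
\ref{small}, (Z1), (Z3) and Cauchy's estimates give
$\|u_n\|_\cX\lesssim\|f\|^n$ for $n=1,2$.

For $h\in\R$ let $\Delta_hg=g(t,x+h,y)-g(t,x,y)$. Then
$\Delta_h\cR=\cR[q']-\cR[q]$ with $q'=e^{ih\xi}q$. Lemma \ref{HY}, with the
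admissible pairs $(6,\frac16)$, $(12,\frac1{12})$ and $(3,-\frac16)$, gives
\begin{gather*}
\|N_6\|_{X_6}+\|N_{12}\|_{X_{12}}\lesssim\|F\|_{L^2},\\
\Big\|\,\|\cC(q'-q)\|_{L^3_{-1/6}}\Big\|_{X_3}\lesssim\|(e^{ih\xi}-1)F\|_{L^2_{-1/2}} .
\end{gather*}
Since $\frac12=\frac13+\frac16=\frac13+\frac2{12}$, Lemma \ref{diff} and
H\"older's inequality yield
\[
\|\Delta_h\cR\|_{X_2}^2\leq Ce^{CR^2}\int\frac{|e^{ih\xi}-1|^2}{|\xi|}\,|F|^2\,dk .
\]
As $\int|e^{ih\xi}-1|^2h^{-2}dh=2\pi|\xi|$, we conclude that
\begin{equation}\label{Besov}
\int_\R\|\Delta_h\cR\|_{X_2}^2\,\frac{dh}{h^2}\leq Ce^{CR^2}\|f\|^2 .
\end{equation}

Let $\Pi_N$, with $N$ dyadic, be the Littlewood--Paley projections in $x$. By the
characterization of Besov norms through differences, the left side of
\eqref{Besov} controls $\sum_NN\|\Pi_N\cR\|_{X_2}^2$. Since $\cR$ is bounded,
$\partial_x\cR=\sum_N\Pi_N\partial_x\cR$ in the sense of distributions. The
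choice $X_2=L^\infty_tL^2_{x,y}$ therefore bounds $\sup_t\|\partial_x\cR(t)\|$.
The choice $X_2=L^4_{t,x,y}$, with the Littlewood--Paley and Minkowski
inequalities, bounds $|D_x|^{-1/2}\partial_x\cR$ in $L^4$.
\end{proof}

We now set
\[
\cW(f)=u[f](0).
\]
Along the complex lines of $\cD$ this map is holomorphic as a distribution and
bounded in $H_\C$, hence holomorphic in $H_\C$. By Remark \ref{soft}(b) it
extends to a bounded holomorphic map on each $\Omega_R$. The extension commutes
with translations and maps $H$ to $H$. By Cauchy's estimates, each of its
derivatives is bounded on bounded subsets of $H$.

For $f\in\cD\cap\Omega_R$ the definition gives $u[f](t)=\cW(U(t)f)$. By density
and weak lower semicontinuity we obtain
\begin{align}
\|\cW(U(\cdot)f)\|_\cX&\leq C\|f\|e^{C\|f\|^2}&&\text{for }f\in H,\label{WX}\\
\cW(U(t)f)&=u^f(t)&&\text{for }f\in H_\C,\ \|f\|<\delta.\label{Wsmall}
\end{align}
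Moreover $\cW(0)=0$ and $d\cW(0)=\mathrm{Id}$.

\section{A convex conserved functional}\label{Fun}

Let $\mathcal T=\partial_xC_c^\infty(\R^2;\C)$, a dense subspace of $H_\C$. Let
$u\in\mathcal T$ be supported in $\{|y|<Y\}$. For $\lambda\in\R$, let $M$ be the
solution, bounded in $x$, of
\begin{equation}\label{heat}
M_y=M_{xx}+2\lambda M_x+uM,\qquad M=1\ \text{ for }y\leq-Y .
\end{equation}
Then $M-1$ is a Schwartz function of $x$. Since $\int u=0$, we may define
\begin{equation}\label{defE}
\cE_\lambda(u)=\int_\R\big(M(x,Y)-1\big)dx=\int_{\R^2}u(M-1),\qquad
\cE(u)=\frac2\pi\int_\R\cE_\lambda(u)\,d\lambda .
\end{equation}
The quantity $\cE_\lambda$ is the classical generating function of the
conservation laws of KP-II; \eqref{heat} is the linear form of the Miura
transform studied in \cite{KM}. The idea of reaching a Sobolev norm by
integrating such a function in the spectral parameter comes from \cite{KVZ,KT}.

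Let $(\mathsf B_s)$ be the Brownian motion with generator $\partial_x^2$, and put
\[
\mathsf X_u=\int_{-Y}^Yu(x-2\lambda y+\mathsf B_{Y-y},y)\,dy .
\]
We have $\int\mathbb E\,\mathsf X_u\,dx=\int u=0$. So the Feynman--Kac formula
gives
\begin{equation}\label{FK}
\cE_\lambda(u)=\int_\R\mathbb E\big[e^{\mathsf X_u}-1-\mathsf X_u\big]\,dx .
\end{equation}

\begin{proposition}\label{PropE}
The functional $\cE$ extends to an entire, translation invariant function on
$H_\C$, and
\begin{equation}\label{upper}
|\cE(u)|\leq C\|u\|^2e^{C\|u\|^2}.
\end{equation}
It has the following properties.
\begin{enumerate}
\item[(a)] If $f\in\cD$ is real, then $\cE(U(t)f)\to\|f\|^2$ as $t\to\pm\infty$.
\item[(b)] If $u,a\in H$, then $\cE(u)\geq0$ and
\[
d^2\cE(u)(a,a)\geq ce^{-C\|u\|^2}\|a\|^2,\qquad\|u\|\lesssim\cE(u)^{1/2}+\cE(u).
\]
\item[(c)] If $u\in\Hi$ is real and $Su\in H$, then $d\cE(u)(Su-6uu_x)=0$.
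\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{The upper bound.} For functions of $x$ put
$|g|_A=\|g\|_{L^\infty}+\|g\|_{\dot H^{1/2}}$. We have
\[
\|gh\|_{\dot H^{1/2}}\lesssim|g|_A|h|_A,\qquad
|g|_A^2\lesssim\|g\|_{L^2}\|g_x\|_{L^2},\qquad
|g|_A^2\lesssim\|g\|_{\dot H^{1/4}}\|g\|_{\dot H^{3/4}} .
\]
For functions of $(x,y)$, let $\|g\|_A$ be the $L^4_y$ norm of $|g|_A$. The first
inequality gives
\begin{equation}\label{tri}
\Big|\int_{\R^2}ugh\Big|\lesssim\|u\|\,\|g\|_A\|h\|_A .
\end{equation}

Define $h^\pm_\lambda$ by
$\widehat{h^\pm_\lambda}=\hat u/(\xi^2\pm i(\eta-2\lambda\xi))$. By the third
inequality, $\|h_\lambda^\pm\|_A^2$ is controlled by the product of the norms in
$L^8_y\dot H^{1/4}_x$ and $L^{8/3}_y\dot H^{3/4}_x$. We use Minkowski's inequality
and then, for fixed $\xi$, the Sobolev embeddings
$\dot H^{3/8}_y\subset L^8_y$ and $\dot H^{1/8}_y\subset L^{8/3}_y$, after
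multiplying by $e^{-2i\lambda\xi y}$. This gives
\begin{equation}\label{hA}
\|h^\pm_\lambda\|_A^2\lesssim\int\rho(\xi,\eta-2\lambda\xi)|\hat u|^2d\xi d\eta,\qquad
\rho(\xi,\eta)=\frac{|\xi|^{\frac12}|\eta|^{\frac34}+|\xi|^{\frac32}|\eta|^{\frac14}}{\xi^4+\eta^2}.
\end{equation}
Since $\int\rho(\xi,\eta-2\lambda\xi)\,d\lambda=C/|\xi|$, we obtain
\begin{equation}\label{Nu}
\mathcal N(u):=\int_\R\big(\|h^+_\lambda\|_A^2+\|h^-_\lambda\|_A^2\big)d\lambda\lesssim\|u\|^2 .
\end{equation}

Write $M-1=h^+_\lambda+w$. Then $w=0$ for $y\leq-Y$, and
\[
w_y-w_{xx}-2\lambda w_x=u(w+h^+_\lambda).
\]
With $\alpha(y)=\|u(\cdot,y)\|_{\dot H^{-1/2}}$, the energy estimate reads
\begin{align*}
\frac12\frac d{dy}\|w\|_{L^2_x}^2+\|w_x\|_{L^2_x}^2
&\leq C\alpha\big(|w|_A^2+|h^+_\lambda|_A^2\big)\\
&\leq\frac12\|w_x\|_{L^2_x}^2+C\alpha^2\|w\|_{L^2_x}^2+C\alpha|h^+_\lambda|_A^2 .
\end{align*}
As $\|\alpha\|_{L^2}=\|u\|$, Gronwall's lemma gives
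$\|M-1\|_A\leq Ce^{C\|u\|^2}\|h^+_\lambda\|_A$. Integrating by parts in $\int uw$
we find
\[
\cE_\lambda(u)=\int uh^+_\lambda+\int uh^-_\lambda(M-1).
\]
After symmetrization in $(\xi,\eta)\mapsto(-\xi,-\eta)$, the first term equals
\[
\int\frac{\xi^2\,\hat u(\xi,\eta)\hat u(-\xi,-\eta)}{\xi^4+(\eta-2\lambda\xi)^2}\,d\xi d\eta .
\]
Its contribution to $\cE$ is
$\cE^{(2)}(u)=\int|\xi|^{-1}\hat u(\xi,\eta)\hat u(-\xi,-\eta)\,d\xi d\eta$, which
is $\|u\|^2$ for real $u$. By \eqref{tri},
\begin{equation}\label{cubic}
|\cE(u)-\cE^{(2)}(u)|\leq C\|u\|e^{C\|u\|^2}\mathcal N(u).
\end{equation}
With \eqref{Nu} this proves \eqref{upper} on $\mathcal T$. Each $\cE_\lambda$ is
translation invariant and entire on the complex lines of $\mathcal T$, with
bounds which are integrable in $\lambda$. So Remark \ref{soft}(b) provides the
extension, and \eqref{cubic} remains true on $H_\C$.

\textbf{Step 2.} \emph{Proof of \textup{(a)}.} If $u=U(t)f$, then
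$h^\pm_\lambda=U(t)f^\pm_\lambda$ with $f^\pm_\lambda\in\cD$. For fixed $\xi$, the
group $U(t)$ is a Schr\"odinger evolution in $y$. So $h^\pm_\lambda$ is
$O(|t|^{-1/2})$ in $L^\infty_yL^2_x$ and bounded in $L^2$. By interpolation and
Bernstein's inequality in $x$, $\|h^\pm_\lambda\|_A\to0$ for each $\lambda$. The
right side of \eqref{hA} does not depend on $t$, so $\mathcal N(U(t)f)\to0$ by
dominated convergence. We conclude by \eqref{cubic}.

\textbf{Step 3.} \emph{Proof of \textup{(b)}.} By density we may take $u$ and $a$
real in $\mathcal T$. From \eqref{FK} we get $\cE(u)\geq0$ and
\[
d^2\cE(u)(a,a)=\frac2\pi\iint\mathbb E\big[e^{\mathsf X_u}\mathsf X_a^2\big]\,dx\,d\lambda .
\]
At $u=0$ this equals $2\|a\|^2$ by \eqref{cubic}. The Cauchy--Schwarz inequality
gives
\[
4\|a\|^4\leq d^2\cE(u)(a,a)\;d^2\cE(-u)(a,a).
\]
The last factor is at most $Ce^{C\|u\|^2}\|a\|^2$, by \eqref{upper} and Cauchy's
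estimates. This proves the lower bound on $d^2\cE$. Since $\cE$ and $d\cE$ vanish
at $0$, we get $\cE(u)\geq c\|u\|^2$ for $\|u\|\leq1$. For $\|u\|\geq1$, convexity
gives $\cE(u)\geq\|u\|\,\cE(u/\|u\|)\geq c\|u\|$.

\textbf{Step 4.} \emph{Proof of \textup{(c)}.} The expression in (c) is continuous
for the norm $\|u\|+\|Su\|+\|u\|_{H^2}$. In this norm $u$ can be approximated by
elements of $\cD\subset\partial_x^2\mathcal S(\R^2)$, and hence by functions
$\partial_x^2\phi$ with $\phi\in C_c^\infty$. So let $u=\phi_{xx}$ and
$v=\phi_{xy}$, with $\phi$ supported in $\{|y|<Y\}$. Then
\[
a:=u_{xxx}+6uu_x+3v_y=-(Su-6uu_x)\in\mathcal T .
\]
Put $L_\lambda=e^{-\theta(\lambda)}Le^{\theta(\lambda)}$ and
$B_\lambda=e^{-\theta(\lambda)}Be^{\theta(\lambda)}-4\lambda^3$. Equation
\eqref{heat} is $L_\lambda M=0$. Let $M^*$ solve the transposed equation, with
$M^*=1$ for $y\geq Y$. Differentiating \eqref{heat} with respect to $u$, and then
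using \eqref{Lax}, we obtain
\[
d\cE_\lambda(u)a=\int M^*aM=\int_{|y|<Y}M^*L_\lambda B_\lambda M
=\Big[\int_\R M^*B_\lambda M\,dx\Big]_{y=-Y}^{y=Y}.
\]
At $y=-Y$ we have $B_\lambda M=0$. At $y=Y$ we have $M^*=1$, and
$B_\lambda M=4((\partial_x+\lambda)^3-\lambda^3)M$ is the $x$-derivative of a
Schwartz function. Both boundary terms vanish.
\end{proof}

\section{Proof of Theorem \ref{Th1}}\label{P1}

\subsection{Existence and uniqueness}\label{exi}
Let $f\in H$ and $u(t)=\cW(U(t)f)$. Let $I$ be a compact interval. The set
\[
\{\cW(sU(t_0)f):\ 0\leq s\leq1,\ t_0\in I\}
\]
is compact in $H$. By (Z2), the KP-II flow $\Gamma_\tau$ is defined and analytic
near this set for $|\tau|\leq T$. For $t_0\in I$ and $|\tau|\leq T$, the function
\[
s\longmapsto\Gamma_\tau\big(\cW(sU(t_0)f)\big)-\cW(sU(t_0+\tau)f)
\]
is analytic on $[0,1]$. It vanishes for small $s$ by \eqref{Wsmall}, hence also
for $s=1$. Thus $u(t_0+\tau)=\Gamma_\tau(u(t_0))$. Covering $I$ by finitely many
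intervals of length $T$, we see that $u$ is a solution in $Z(I)$. By (Z2) it is
the only one with initial value $\cW(f)$.

\subsection{Scattering}
The maps
\[
\Psi_t(f)=U(-t)\cW(U(t)f)
\]
are holomorphic on $\Omega_R$ and bounded there uniformly in $t$. By
\eqref{Wsmall}, (Z3) and Lemma \ref{small}, $\Psi_t(f)\to f$ as $t\to\pm\infty$
when $\|f\|<\delta$. Given $f\in\Omega_R$, we apply Vitali's theorem to
$s\mapsto\Psi_t(sf)$ on the convex set $\{s\in\C:sf\in\Omega_R\}$. It gives
$\Psi_t(f)\to f$. By Cauchy's formula the derivatives converge too. So for
$f,a\in H$ and $t\to\pm\infty$,
\begin{equation}\label{Psi}
\Psi_t(f)\to f,\qquad d\Psi_t(f)a\to a,\qquad d^2\Psi_t(f)(a,a)\to0 .
\end{equation}
The first limit is \eqref{scat}. By equicontinuity it is uniform on compact
subsets of $H$.

It follows that $\cW$ is injective on $H$. Indeed, if $\cW(f)=\cW(f')$, then the
two solutions coincide by \S\ref{exi}, and \eqref{scat} gives $f=f'$.

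\subsection{The trace formula}
We claim that
\begin{equation}\label{trace}
\cE(\cW(f))=\|f\|^2,\qquad f\in H .
\end{equation}
By density we may assume $f\in\cD$. Then $u(t)=\cW(U(t)f)$ belongs to
$C(\R;\Hi)\cap C^1(\R;H)$, and the equation shows that $Su=u_t+6uu_x\in H$. By
Proposition \ref{PropE}(c), $\cE(u(t))$ is constant. Since $\cE$ is Lipschitz on
bounded sets, \eqref{scat} and Proposition \ref{PropE}(a) give
\[
\cE(u(0))=\lim_{t\to\infty}\cE(U(t)f)=\|f\|^2 .
\]

\subsection{Surjectivity of the wave operator}
Consider the antisymmetric form $\varpi(a,b)=\int a\,\partial_x^{-1}b$ on $H$. It
satisfies $|\varpi(a,b)|\leq\|a\|\|b\|$ and is invariant under $U(t)$. We claim
that
\begin{equation}\label{sympl}
\varpi\big(d\cW(f)a,\,d\cW(f)b\big)=\varpi(a,b).
\end{equation}
We may assume $f,a,b\in\cD$. The functions $\alpha(t)=U(t)d\Psi_t(f)a$ and
$\beta(t)=U(t)d\Psi_t(f)b$ belong to $C(\R;\Hi)$ and solve the linearized
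equation $\alpha_t=S\alpha-6(u\alpha)_x$. Therefore
\[
\frac d{dt}\varpi(\alpha,\beta)=6\int u\alpha\beta-6\int u\alpha\beta=0 .
\]
Letting $t\to\infty$ and using \eqref{Psi}, we get \eqref{sympl}.

Take $b=\partial_x|D_x|^{-1}a$, so that $\|b\|=\|a\|$ and $\varpi(a,b)=\|a\|^2$.
For $\|f\|\leq R$, \eqref{sympl} gives
\[
\|a\|\leq K\|d\cW(f)a\| .
\]
Since $d\cW(0)=\mathrm{Id}$, the method of continuity shows that $d\cW(f)$ is
invertible, with inverse of norm at most $K$.

Let $\varphi\in H$. The vector field $f\mapsto d\cW(f)^{-1}\varphi$ is Lipschitz
on bounded sets. Its integral curve with $f(0)=0$ satisfies
$\cW(f(s))=s\varphi$. By \eqref{trace}, $\|f(s)\|^2=\cE(s\varphi)$, which is
bounded for $0\leq s\leq1$ by \eqref{upper}. So the curve exists up to $s=1$, and
$\varphi=\cW(f(1))$.

Thus $\cW$ is an analytic diffeomorphism of $H$. Its inverse is bounded on
bounded sets by \eqref{trace} and \eqref{upper}, and so are the derivatives of
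the inverse, by the chain rule. Finally $\cE(u(t))=\|f\|^2=\cE(\varphi)$ for all
$t$. So \eqref{bounds} follows from \eqref{scat}, Proposition \ref{PropE}(b),
\eqref{upper} and \eqref{WX}. \qed

\section{Proof of Theorem \ref{Th2}}\label{P2}

In this section $K$ depends only on a bound $R$ for the initial values, and not
on $\nu$.

\subsection{Change of variables}
Let $\varphi\in\Hi$ be real, and put $f_\nu(t)=\cW^{-1}(u_\nu(t))$. By Remark
\ref{soft}(a), $f_\nu\in C([0,\infty);\Hi)$. Comparing Duhamel's formulas for
\eqref{KPB} and \eqref{KP}, we see that
\[
u_\nu(t+\tau)=\Gamma_\tau(u_\nu(t))+\tau\nu\,\partial_x^2u_\nu(t)+o(\tau)\qquad\text{in }H .
\]
We apply $\cW^{-1}$ and use $\cW^{-1}\circ\Gamma_\tau=U(\tau)\cW^{-1}$. It follows
that $U(-t)f_\nu(t)$ is of class $C^1$, and that in this sense
\begin{equation}\label{feq0}
\partial_tf_\nu=Sf_\nu+\nu\,d\cW(f_\nu)^{-1}\partial_x^2u_\nu .
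\end{equation}
Since $\cW$ commutes with translations, any $u=\cW(f)$ with $f\in\Hi$ satisfies
\begin{equation}\label{chain}
u_x=d\cW(f)f_x,\qquad u_{xx}=d\cW(f)f_{xx}+d^2\cW(f)(f_x,f_x).
\end{equation}
So $f=f_\nu$ solves
\begin{equation}\label{feq}
f_t=Sf+\nu f_{xx}+\nu Q(f)(f_x,f_x),\qquad Q(f)=d\cW(f)^{-1}d^2\cW(f).
\end{equation}
By Theorem \ref{Th1}, $Q$ is bounded and Lipschitz on bounded subsets of $H$, with
values in the bounded bilinear maps on $H$.

\subsection{Uniform bounds}
By \eqref{trace} and \eqref{feq0},
\[
\frac d{dt}\cE(u_\nu)=\frac d{dt}\|f_\nu\|^2=\nu\,d\cE(u_\nu)\partial_x^2u_\nu
=-\nu\,d^2\cE(u_\nu)(\partial_xu_\nu,\partial_xu_\nu).
\]
The last equality comes from differentiating twice the translation invariance of
$\cE$. By Proposition \ref{PropE}(b), $\cE(u_\nu)$ is nonincreasing, and the first
bound in \eqref{unif} follows with \eqref{upper}. The lower bound on $d^2\cE$
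then gives $\nu\int_0^\infty\|\partial_xu_\nu\|^2dt\leq K$. With \eqref{chain} we
obtain
\begin{equation}\label{Enu}
\|u_\nu\|_{E_\nu}+\|f_\nu\|_{E_\nu}\leq K .
\end{equation}

\subsection{Dependence on the data}
Let $g\in C([0,\infty);\Hi)$ satisfy $\|g\|_{E_\nu}\leq K$ and solve \eqref{feq}
with an additional source term $e\in L^1([0,\infty);H)$. Put $z=f_\nu-g$ and
$\gamma=\|\partial_xf_\nu\|+\|g_x\|$. Then
\begin{align*}
\frac12\frac d{dt}\|z\|^2+\nu\|z_x\|^2
&\leq K\nu\|z\|\big(\gamma^2\|z\|+\gamma\|z_x\|\big)+\|z\|\|e\|\\
&\leq\frac\nu2\|z_x\|^2+K\nu\gamma^2\|z\|^2+\|z\|\|e\| .
\end{align*}
Since $\nu\int_0^\infty\gamma^2dt\leq K$, Gronwall's lemma gives
\begin{equation}\label{stab}
\|f_\nu-g\|_{E_\nu}\leq K\Big(\|f_\nu(0)-g(0)\|+\int_0^\infty\|e\|\,dt\Big).
\end{equation}
Take $g=\cW^{-1}(\tilde u_\nu)$ and $e=0$. By \eqref{chain}, \eqref{Enu} and the
bounds on $\cW^{\pm1}$, we get the second estimate in \eqref{unif} for data in
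$\Hi$. By density the solution map extends to $H$, and \eqref{unif} persists.
Since $\|u\|_{L^2}^2\leq\|u\|\|u_x\|$, convergence in $E_\nu$ implies convergence
in $L^4_tL^2_{x,y}$. So the extension solves \eqref{KPB} in the sense of
distributions.

\subsection{The inviscid limit}
Both terms in \eqref{limit} are Lipschitz functions of $\varphi$ on bounded sets,
uniformly in $t$ and $\nu$. We may therefore assume $\varphi\in\Hi$. Put
\[
f_0=\cW^{-1}(\varphi),\qquad h_s=e^{s\partial_x^2}f_0,\qquad g(t)=U(t)h_{\nu t}.
\]
We have $\int_0^\infty\|\partial_xh_s\|^2ds\leq\frac12\|f_0\|^2$, so
$\|g\|_{E_\nu}\leq K$. The function $g$ solves \eqref{feq} with the source
$e=-\nu Q(g)(g_x,g_x)$. With the change of variable $s=\nu t$,
\[
\int_0^\infty\|e\|\,dt\leq
K\int_0^\infty\big\|d^2\Psi_{s/\nu}(h_s)(\partial_xh_s,\partial_xh_s)\big\|\,ds .
\]
The integrand is at most $K\|\partial_xh_s\|^2$. For each $s>0$ it tends to $0$
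as $\nu\to0$, by \eqref{Psi}. Dominated convergence and \eqref{stab} give
\begin{equation}\label{almost}
\lim_{\nu\to0}\ \sup_{t\geq0}\|u_\nu(t)-\cW(U(t)h_{\nu t})\|=0 .
\end{equation}

It remains to estimate
\[
\big\|\cW(U(t)h_{\nu t})-e^{\nu t\partial_x^2}u(t)\big\|
=\big\|\Psi_t(h_{\nu t})-e^{\nu t\partial_x^2}\Psi_t(f_0)\big\| .
\]
This is at most $\|\Psi_t(h_{\nu t})-h_{\nu t}\|+\|\Psi_t(f_0)-f_0\|$. The set
$\{h_s:s\geq0\}\cup\{0\}$ is compact in $H$. So, given $\epsilon>0$, there is $T$
such that this bound is less than $\epsilon$ for all $t\geq T$ and all $\nu$. On
$[0,T]$ the expression tends to $0$ uniformly as $\nu\to0$, because the maps
$\Psi_t$ are uniformly Lipschitz on bounded sets and
$\{\Psi_t(f_0):0\leq t\leq T\}$ is compact. Together with \eqref{almost}, this
proves \eqref{limit}. \qed

\section{Sharpness of the bound: proof of Theorem \ref{Th3}}\label{Ex}

There is $C_0>0$ such that, for all $\ell\geq1$, the event
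$\{\sup_{s\leq4\ell}|\mathsf B_s|\leq1\}$ has probability at least $e^{-C_0\ell}$.
Choose a real $\phi\in\partial_xC_c^\infty(\R)$ with $\phi\geq C_0$ on $[-3,3]$,
and a nonnegative $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. Set
\[
\varphi_\ell(x,y)=\phi(x)\chi(y/\ell).
\]
Then $\varphi_\ell\in\mathcal T$ and $\|\varphi_\ell\|^2=C_1\ell$ for a constant
$C_1>0$.

We use \eqref{FK} with $Y=2\ell$. If $|x|\leq1$ and $|\lambda|\leq1/(4\ell)$, then
on the above event the path $y\mapsto x-2\lambda y+\mathsf B_{Y-y}$ stays in
$[-3,3]$. Hence $\mathsf X_{\varphi_\ell}\geq2C_0\ell$ there. The integrand in
\eqref{FK} is always nonnegative, so for large $\ell$
\[
\cE(\varphi_\ell)\geq\frac c\ell\,e^{-C_0\ell}\big(e^{2C_0\ell}-1-2C_0\ell\big)\geq e^{C_0\ell/2}.
\]
By \eqref{scat} and \eqref{trace}, the solution with initial value $\varphi_\ell$
satisfies
\[
\lim_{t\to\pm\infty}\|u(t)\|^2=\cE(\varphi_\ell)\geq
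\exp\Big(\frac{C_0}{2C_1}\|\varphi_\ell\|^2\Big).
\]
This proves Theorem \ref{Th3}. \qed

\begin{thebibliography}{99}

\bibitem{ABF} M. J. Ablowitz, D. Bar Yaacov and A. S. Fokas, \emph{On the inverse
scattering transform for the Kadomtsev--Petviashvili equation}, Stud. Appl. Math.
69 (1983), 135--143.

\bibitem{BBC} L. Baratchart, A. Borichev and S. Chaabi, \emph{Pseudo-holomorphic
functions at the critical exponent}, J. Eur. Math. Soc. 18 (2016), 1919--1960.

\bibitem{Bo} J. Bourgain, \emph{On the Cauchy problem for the
Kadomtsev--Petviashvili equation}, Geom. Funct. Anal. 3 (1993), 315--341.

\bibitem{BU} R. M. Brown and G. Uhlmann, \emph{Uniqueness in the inverse
conductivity problem for nonsmooth conductivities in two dimensions}, Comm.
Partial Differential Equations 22 (1997), 1009--1027.

\bibitem{Ch} X. Chen, \emph{Scattering for the KP-II equation}, preprint,
arXiv:2610.13753.

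\bibitem{CF} R. R. Coifman and C. Fefferman, \emph{Weighted norm inequalities for
maximal functions and singular integrals}, Studia Math. 51 (1974), 241--250.

\bibitem{GW} Z. Guo and B. Wang, \emph{Global well-posedness and inviscid limit
for the Korteweg--de Vries--Burgers equation}, J. Differential Equations 246
(2009), 3864--3901.

\bibitem{Ha} M. Hadac, \emph{Well-posedness for the Kadomtsev--Petviashvili II
equation and generalisations}, Trans. Amer. Math. Soc. 360 (2008), 6555--6572.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering
for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire 26 (2009), 917--941; erratum, 27 (2010), 971--972.

\bibitem{IM} P. Isaza and J. Mej\'ia, \emph{Global solution for the
Kadomtsev--Petviashvili equation (KPII) in anisotropic Sobolev spaces of negative
indices}, Electron. J. Differential Equations 2003, No. 68.

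\bibitem{KaP} T. Kappeler and J. P\"oschel, \emph{KdV \& KAM}, Springer, 2003.

\bibitem{KM} C. E. Kenig and Y. Martel, \emph{Global well-posedness in the energy
space for a modified KP II equation via the Miura transform}, Trans. Amer. Math.
Soc. 358 (2006), 2447--2488.

\bibitem{KVZ} R. Killip, M. Vi\c san and X. Zhang, \emph{Low regularity
conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018), 1062--1090.

\bibitem{KT} H. Koch and D. Tataru, \emph{Conserved energies for the cubic
nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. 167 (2018),
3207--3313.

\bibitem{Ko} B. Kojok, \emph{Sharp well-posedness for
Kadomtsev--Petviashvili--Burgers (KPBII) equation in $\R^2$}, J. Differential
Equations 242 (2007), 211--247; arXiv:math/0605547.

\bibitem{LMPT} M. T. Lacey, K. Moen, C. P\'erez and R. H. Torres, \emph{Sharp
weighted bounds for fractional integral operators}, J. Funct. Anal. 259 (2010),
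1073--1097.

\bibitem{MR} L. Molinet and F. Ribaud, \emph{The global Cauchy problem in
Bourgain's-type spaces for a dispersive dissipative semilinear equation}, S
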